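\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage{algorithm,algorithmic}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Random Date Iteration Method: Overcoming the Curse of Depth in Stopping Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The value of a zero-sum stopping game with $T$ dates is an expectation nested $T$ times. Nested sampling computes it at a cost that is independent of the dimension but exponential in $T$. The known remedies rely on convexity, discounting or a weak nonlinearity, none of which is available for games. We propose a random date iteration (RDI) method, in which each iteration keeps a small random set of dates, drawn with the help of the previous iterates. We prove that RDI computes the value of any stopping game with payoffs in $[0,1]$ to accuracy $\eps$ at expected cost $O(T\eps^{-p})$. The exponent $p$ is an absolute, though very large, constant, and only a simulator of the underlying process is needed. The cost remains polynomial for nested expectations whose nondecreasing, nonexpansive links are first convex and then concave. Without this shape condition it is $(T/\eps)^{O(\log(1/\eps))}$. Game options and stiff reaction--diffusion equations in high dimension serve as examples.
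\end{abstract}

\section{Introduction}
Nested expectations arise whenever a present value depends nonlinearly on the expectation of a future one. We consider the backward recursion
\begin{equation}\label{rec}
Y_T=g(X_T),\qquad Y_t=f\bigl(X_t,\E_tY_{t+1}\bigr),\quad 0\le t<T.
\end{equation}
Here $X_0=x_0,X_1,\dots,X_T$ is a Markov chain on an arbitrary measurable space, and $\E_t$ is the conditional expectation given its history up to date $t$. The state includes the date and may include the whole past, so path dependence is allowed, and we write $Y_t=Y(X_t)$. All functions are measurable, $g$ takes values in $[0,1]$, and each \emph{link} $f(x,\cdot):[0,1]\to[0,1]$ is nondecreasing and $1$-Lipschitz. The task is to compute $Y_0$.

The main example is the stopping game of Dynkin \cite{Dynkin}. Write $[y]_a^b=\min\{b,\max\{a,y\}\}$ for $a\le b$, and take
\begin{equation}\label{dynkin}
f(x,y)=[y]_{l(x)}^{u(x)},\qquad 0\le l\le u\le 1,\qquad l=u=g\ \text{ at date }T.
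\end{equation}
Then $Y_0$ is the value of the game in which a maximizer chooses a stopping time $\tau\le T$, a minimizer chooses a stopping time $\sigma\le T$, and the payoff is
\begin{equation}\label{payoff}
l(X_\tau)\I_{\tau\le\sigma}+u(X_\sigma)\I_{\sigma<\tau};
\end{equation}
see \cite{Neveu}. Such games describe callable and convertible contracts \cite{Kifer} and discretize double obstacle problems.

Numerical methods for \eqref{rec} are of two kinds. Methods of the first kind approximate the function $Y$ on a grid or by regression \cite{LS,BevJ}. They are often fast, but their accuracy depends on an approximation space, and no small space is known to work for general high-dimensional data. Methods of the second kind replace each expectation by an average over simulated successors \cite{BG}. They do not see the dimension. However, the simulation tree branches at every date, so its size is exponential in $T$. We call this the curse of depth.

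A full sum that is too expensive to evaluate in every iteration also appears in radiative transport. The random source iteration of Fu, Li and Tang \cite{FLT} replaces the sum over all ordinates by a few randomly drawn ones. The drawing probabilities come from the previous step, the resulting noise has conditional mean zero, and a contraction keeps it from building up.

In this paper we propose a random date iteration (RDI) method, whose random selection of dates resembles that selection of ordinates. Coarse estimates of $Y$ are turned into a control variate with conditional mean zero. Each date is then kept with a probability that reflects the risk, after this control variate is subtracted, of postponing a decision to stop. The game on the kept dates has fewer dates and almost the same value, and the procedure is repeated until a bounded number of dates remains. The recursion is nonlinear, so the selection is not exactly unbiased, and we control its bias by a comparison argument. The contraction comes from the accuracy: an estimate of accuracy $\delta$ only calls estimates of accuracy $k\delta/2$ for large $k$, and the number of such calls is a fixed power of $k$.

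The resulting cost is linear in $T$ and polynomial in $1/\eps$, with no assumption on the chain. To our knowledge, no dimension-free method with cost polynomial in $T$ was known for general stopping games, even at a fixed accuracy. The argument uses no convexity, and this has a second benefit: games can serve as a building block for other links. We obtain polynomial cost for links that are convex and then concave, and quasi-polynomial cost for all links in \eqref{rec}.

Several earlier works reduce the dependence on the depth. The closest is that of Chen and Goldberg \cite{CG}. For one player, that is for $u\equiv1$ before date $T$, they reach accuracy $\eps$ at cost $\exp(O(\eps^{-2}))T^{O(1/\eps)}$. Their expansion starts from the pathwise maximum of the reward, which is not an upper or lower bound of the required kind when there are two players. Recursive estimators for one player also appear in \cite{AAIKS}. Cetin, Chen and Goldberg \cite{CCG} treat online packing by convex optimization, at a cost exponential in a power of $1/\eps$. Randomized multilevel estimators \cite{MUSE,SW} are designed for a fixed depth. Multilevel Picard methods \cite{HJKNW,BJK} allow many dates when the links are small perturbations of the identity, but their constants are exponential in the accumulated Lipschitz constant of the perturbations. For discounted problems they have polynomial cost with an exponent that grows as the discount factor tends to one \cite{BJKK}.

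We borrow two devices. Subtracting a martingale from the payoff goes back to \cite{Rogers,HK}, and building it from unbiased inner simulations to \cite{AB}. Calling coarse estimates often and fine estimates rarely is the multilevel principle \cite{Heinrich,Giles}, in the recursive form of \cite{HJKNW}.

Section \ref{sec:method} describes the method and states the theorems, and Section \ref{sec:proof} proves them. Section \ref{sec:examples} treats two continuous-time examples. Section \ref{sec:discussion} discusses what remains open.

\section{RDI method and its properties}\label{sec:method}

\subsection{The RDI method}
We describe the method for \eqref{dynkin} and a target accuracy $\delta$. Values are measured in units of $\delta$.

The method builds a sequence of auxiliary games. A \emph{game} consists of a Markov chain $Z_0,\dots,Z_n$ with a fixed initial state, which can be simulated from any of its states, and of obstacles $l_r\le u_r$ that can be read from $Z_r$. A \emph{solution} is a sequence $W_r=W_r(Z_r)$ with
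\begin{equation}\label{sol}
l_n\le W_n\le u_n,\qquad W_r=[\E_rW_{r+1}]_{l_r}^{u_r}\quad(r<n).
\end{equation}
The game has \emph{range} $\varrho$ if all obstacle values lie in one interval of length $\varrho$. It has \emph{width} $H$ if $u_r-l_r\le H$ always. It has \emph{size} $k$ if $n\le k^{100}$ and it has range $k^{100}$.

Each state $z$ also records a state $x(z)$ of the original chain and a real \emph{offset} $o(z)$, with $x(Z_0)=x_0$ and $o(Z_0)=0$. The intention is that $o(z)+Y(x(z))/\delta$ is close to a solution. New quantities introduced below are appended to the state, so the process remains Markov. Every sample uses fresh randomness. To \emph{freeze} a game at a stopping time $\sigma$ means to repeat the state $Z_\sigma$ from then on.

One \emph{stage} of RDI has a large integer parameter $k$ and receives a game of size $k$. By repeating the final state we may assume $n=k^{100}$. The stage uses an \emph{oracle} $\widehat Y(x)$, which is meant to estimate $Y(x)$ within $k\delta/2$. It consists of four steps, each applied to the game produced by the step before.

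\paragraph{Step 1: centering.}
At every state compute $w_r=o(Z_r)+\widehat Y(x(Z_r))/\delta$. The number $w_0$ is computed once and becomes part of the initial state. The transition from $r$ to $r+1$ also draws $k^{404}$ independent copies of $w_{r+1}$ given $Z_r$, with mean $\bar w_r$. Put
\[
S_0=w_0,\qquad S_{r+1}=S_r+[\bar w_r-w_r]_{-2k}^{2k},\qquad
\bar l_r=[l_r-w_r]_{-k}^{k},\qquad \bar u_r=[u_r-w_r]_{-k}^{k}.
\]
The new obstacles are $S_r+\bar l_r$ and $S_r+\bar u_r$, and $S_r-w_r$ is added to the offset. The width is now $2k$.

\paragraph{Step 2: limiting the oscillation.}
Let $m=k^{50}$ and $\lambda=k^{27}$. Divide the dates into $m$ blocks $(s,s+m]$, where $s$ is a multiple of $m$. Freeze the game at the first date $r$ with $|S_r-S_s|>\lambda$, where $s$ is the left end of the block of $r$. Afterwards
\begin{equation}\label{osc}
|S_r-S_s|\le\lambda+2k\le2\lambda\qquad(s\le r\le s+m).
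\end{equation}

\paragraph{Step 3: an unbiased control variate.}
For $s\le r<s+m$, the transition from $r$ to $r+1$ also draws $n$ continuations of the Step 2 chain from $Z_r$, and $n$ from $Z_{r+1}$. Let $F_r$ and $G_r$ be the respective sample means of $S_{s+m}$. Then
\[
\widehat M_0=0,\qquad \widehat M_{r+1}=\widehat M_r+G_r-F_r
\]
is a martingale. Subtract $\widehat M_r$ from both obstacles and from the offset. Freeze the game at the first date with $|S_r-\widehat M_r-S_0|>k^{29}$. This quantity changes by at most $2k+4\lambda$ per date, so the new game has width $H=2k$ and range $\varrho=3k^{29}$.

\paragraph{Step 4: random selection of dates.}
This step applies to any game of width $H$ and range $\varrho$, where $1\le H\le\varrho$ are integers. Let $R=k\varrho$. For a level $\theta\in k^{-1}\mathbb Z$, call a date \emph{high} if $l_r\ge\theta$ and \emph{low} if $u_r\le\theta-1/k$. A \emph{switch} at level $\theta$ is a high date such that the latest earlier high or low date was low, or the same with the two words exchanged. Switches are possible at no more than $R$ levels.
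\begin{enumerate}
\item[(a)] Freeze the game as soon as the number of switches, summed over all levels, reaches $kHR^2$.
\item[(b)] At a date $0<r<n$, let $\theta$ be the largest level for which $r$ is high. A \emph{lower probe} is an independent continuation from $Z_r$ of the chain in (a), run until its next date that is high for $\theta$, low for $\theta$, or equal to $n$. The probe succeeds if that date is high and fails otherwise. An \emph{upper probe} uses the smallest level for which $r$ is low, and succeeds if it ends at a low date. Run $R$ probes of each kind, and \emph{select} $r$ if one of them fails. Always select $0$ and $n$.
\item[(c)] The new chain lists the states at the selected dates, and repeats the final state once date $n$ is reached. Cut it after $n'=k^2H^2R^3$ transitions.
\end{enumerate}
Within a stage, $R=3k^{30}$ and $n'=108k^{94}\le k^{95}$. Thus a stage lowers both the number of dates and the range from $k^{100}$ to at most $k^{95}$.

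Fix a sufficiently large absolute constant $k_0$ and let $k_{i+1}=\lfloor k_i^{1.05}\rfloor$. Then
\begin{equation}\label{ki}
k_{i+1}^{95}\le k_i^{100},\qquad k_{i+1}\ge k_i^{1.04}\ge2k_i,\qquad k_1k_2\cdots k_i\le k_i^{26}.
\end{equation}
A stage with parameter $k_i$ therefore turns a game of size $k_i$ into one of size $k_{i-1}$. The repetition numbers $\nu_i=O(\log k_i)$ in Algorithm \ref{alg} are fixed in Section \ref{sec:mainproof}. The games are never tabulated: each is represented by its simulator, which calls the simulator of the game before it.

\begin{algorithm}[ht]
\caption{Random Date Iteration, $\mathrm{RDI}(x_0,\delta)$}\label{alg}
\begin{algorithmic}[1]
\STATE If $\delta\ge1/2$, return $1/2$. If $x_0$ is a state at date $T$, return $g(x_0)$.
\STATE Let $I\ge1$ be the smallest index with $k_I\ge1/\delta$.
\STATE Take the original chain started at $x_0$, with obstacles $l/\delta$, $u/\delta$ and offset $0$. Apply Step 4 with $k=H=\varrho=k_I$.
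\FOR{$i=I,I-1,\dots,1$}
\STATE Apply Steps 1--4 with $k=k_i$. The oracle $\widehat Y(x)$ is the median of $\nu_i$ independent runs of $\mathrm{RDI}(x,k_i\delta/2)$.
\ENDFOR
\STATE In the last game, simulate a tree with $40k_0^{400}$ children per node. Evaluate \eqref{sol} on this tree with terminal values $l_n$, and return $\delta$ times the value at the root.
\end{algorithmic}
\end{algorithm}

\subsection{Main theoretical results}
We charge one unit for simulating a transition of $X$ from a given state, for evaluating $f$, $g$, $l$ or $u$, for drawing a uniform random number, and for an arithmetic operation. The dimension enters only through the actual price of these units. Throughout, $\eps,\beta\in(0,1/2)$, and an \emph{$(\eps,\beta)$-estimate} is a random number whose error exceeds $\eps$ with probability at most $\beta$. The constants $C,p,p'$ are absolute.

\begin{theorem}[stopping games]\label{thm:game}
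For the links \eqref{dynkin}, an $(\eps,\beta)$-estimate of $Y_0$ can be computed at expected cost at most
\[
C\,T\,\eps^{-p}\log(1/\beta).
\]
Moreover, each player has a stopping rule that computes one $(\eps/3,\eps/(3T))$-estimate per date and guarantees the expected payoff $Y_0$ up to $\eps$ against every opponent.
\end{theorem}

Call a link \emph{S-shaped} if it has a version of its derivative $f'$ for which every set $\{y:f'(y)>a\}$ is an interval. This includes convex links, concave links, and links that are convex up to some point and concave after it.

\begin{theorem}[S-shaped links]\label{thm:S}
If every link in \eqref{rec} is S-shaped, an $(\eps,\beta)$-estimate of $Y_0$ can be computed at expected cost at most $C(T/\eps)^{p'}\log(1/\beta)$.
\end{theorem}

\begin{theorem}[general links]\label{thm:gen}
For arbitrary nondecreasing $1$-Lipschitz links, an $(\eps,\beta)$-estimate of $Y_0$ can be computed at expected cost at most $(T/\eps)^{C\log(1/\eps)}\log(1/\beta)$.
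\end{theorem}

The Lipschitz constant $1$ cannot be replaced by any $L>1$. Indeed, take $f(y)=[\frac12+L(y-\frac12)]_0^1$, let the chain be deterministic until the last date, and let $g$ be a coin with mean $\frac12\pm\frac12L^{-T}$. Then $Y_0$ equals $1$ or $0$, and telling the two coins apart takes order $L^{2T}$ samples.

\section{Proof of the Theorems}\label{sec:proof}

\subsection{Notation and a priori estimate}
Let $V^-$ and $V^+$ be the solutions of a game with terminal values $l_n$ and $u_n$. Every solution lies between them. In each game we also distinguish one solution $V$, which is used only in the analysis. Define the \emph{defect} and the \emph{spread} by
\[
\mathsf d=\sup_z\bigl|V(z)-o(z)-Y(x(z))/\delta\bigr|,\qquad \mathsf s=V_0^+-V_0^-,
\]
where the supremum is over the states that the construction can produce. We call $\mathsf d+\mathsf s$ the \emph{error} of the game. Since $o(Z_0)=0$,
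\begin{equation}\label{err}
|V_0^--Y(x_0)/\delta|\le\mathsf d+\mathsf s.
\end{equation}
The original game, with $V=Y/\delta$, has error zero.

When a game is frozen at $\sigma$, we distinguish the solution $V_{r\wedge\sigma}$, so the defect does not increase. The value $\sigma=\infty$ means that no freezing occurs. To control the spread, consider a solution $W$ of a game of width $H$ and put
\[
A_r=\sum_{j<r}|W_j-\E_jW_{j+1}|,\qquad \rho_W=\max\{r\le n:A_r<H\}.
\]
Since $A_{r+1}$ is known at date $r$, the date $\rho_W$ is a stopping time. Up to $\rho_W$, the process $W$ differs from a martingale by a drift of total variation less than $H$. The next lemma says that later dates do not matter.

\begin{lemma}[freezing]\label{lem:freeze}
Freezing a game of width $H$ at $\sigma$ increases its spread by at most
\[
2H\max_{W\in\{V^-,V^+\}}\P(\sigma\le\rho_W).
\]
\end{lemma}
\begin{proof}
Let $W=V^+$, and let $W'$ be the largest solution of the frozen game. Up to $\sigma\wedge n$, the difference $D=W'-W$ satisfies $0\le D\le H$, and $D_n=0$ on $\{\sigma=\infty\}$. Let $r<\sigma\wedge n$ and $a_r=W_r-\E_rW_{r+1}$. If $a_r<0$, then $W_r=u_r$ and $D_r=0$. If $a_r\ge0$, we use $W'_r\le\max\{W_r,\E_rW'_{r+1}\}$. In both cases
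\[
D_r\le(\E_rD_{r+1}-|a_r|)^+.
\]
By Jensen's inequality, $(D_r-A_r)^+$ is a submartingale up to $\sigma\wedge n$. Hence
\[
D_0\le H\,\P(\sigma\le n,\ A_\sigma<H)=H\,\P(\sigma\le\rho_W).
\]
The argument for $V^-$ is symmetric.
\end{proof}

\subsection{The error of one stage}
In this subsection the input game has size $k\ge k_0$ and defect at most $1$. We assume that every answer of the oracle is within $k\delta/2$ of the true value; Section \ref{sec:mainproof} removes this assumption.

\begin{lemma}[centering]\label{lem:center}
Step 1 increases the error by at most $3/k$.
\end{lemma}
\begin{proof}
We have $|w_r-V_r|\le k/2+1\le k$. Consider first the chain $(Z_r,w_r)$ with the obstacles
\[
w_r+\bar l_r=\max\{l_r,w_r-k\},\qquad w_r+\bar u_r=\min\{u_r,w_r+k\}.
\]
These are tighter than the old obstacles and still enclose $V_r$, so $V$ remains a solution. The largest solution $W^+$ of this intermediate game is at most $V^+$. This holds at date $n$, and by backward induction
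\[
W_r^+\le\max\bigl\{w_r+\bar l_r,\ \min\{\E_rV^+_{r+1},u_r\}\bigr\}\le\max\{V_r,V_r^+\}=V_r^+.
\]
Similarly, the smallest solution is at least $V^-$.

Let $W$ be a solution of the intermediate game. Put $\bar W=W-w$ and $\mu_r=\E_rw_{r+1}-w_r$. Then
\begin{equation}\label{centered}
\bar W_r=\bigl[\mu_r+\E_r\bar W_{r+1}\bigr]_{\bar l_r}^{\bar u_r}.
\end{equation}
Since $\bar W$, $\bar l$ and $\bar u$ are bounded by $k$ in absolute value, we may replace $\mu_r$ by $[\mu_r]_{-2k}^{2k}$ in \eqref{centered}.

Let $W'$ be the solution of the Step 1 game with $W'_n=S_n+\bar W_n$. Then $W'-S$ satisfies \eqref{centered} with $\E_r[\bar w_r-w_r]_{-2k}^{2k}$ in place of $[\mu_r]_{-2k}^{2k}$. These two numbers differ by at most
\[
\E_r|\bar w_r-\E_rw_{r+1}|\le(k^{100}+2k)/k^{202}\le k^{-101}.
\]
Clipping is $1$-Lipschitz, so $|W'-S-\bar W|\le nk^{-101}=1/k$ at every state. Taking $W=V$ defines the new distinguished solution and shows that the defect grows by at most $1/k$. Taking the two extreme solutions shows that the spread grows by at most $2/k$.
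\end{proof}

\begin{lemma}[control variate]\label{lem:cv}
Steps 2 and 3 together increase the error by at most $73/k$.
\end{lemma}
\begin{proof}
\emph{Step 2.} Let $W$ be a solution of the Step 1 game and let $M$ be its martingale part. We have $|W_r-S_r|\le k$ and $|W_{r+1}-S_r|\le3k$, so the increments of $M$ are bounded by $6k$. For $s\le r\le\rho_W$,
\[
|S_r-S_s|\le|M_r-M_s|+4k.
\]
Freezing at or before $\rho_W$ thus requires $|M_r-M_s|\ge\lambda/2$ within some block. By the maximal Azuma inequality, this has probability at most
\[
2m\exp\Bigl(-\frac{\lambda^2}{288k^2m}\Bigr)=2k^{50}e^{-k^2/288}\le k^{-3}.
\]
By Lemma \ref{lem:freeze}, the spread grows by at most $1/k$.

\emph{Step 3.} Subtracting the martingale $\widehat M$ from the obstacles subtracts it from $V$ and $V^\pm$. It changes neither their drifts nor the error. Let $W$ be a solution of the Step 2 game and $\rho=\rho_W$. We claim that
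\begin{equation}\label{claim}
\E\max_{r\le\rho}|S_r-\widehat M_r-S_0|\le18\lambda.
\end{equation}
Given \eqref{claim}, freezing at or before $\rho$ has probability at most $18/k^2$. Lemma \ref{lem:freeze} with $H=2k$ then bounds the growth of the spread by $72/k$.

To prove \eqref{claim}, let $M^\circ$ be the martingale with $M_0^\circ=0$ and increments $\E_{r+1}S_{s+m}-\E_rS_{s+m}$ for $s\le r<s+m$. By \eqref{osc}, the increments of the martingale $\widehat M-M^\circ$ have variance at most $8\lambda^2/n$. Doob's inequality gives
\[
\E\max_r|\widehat M_r-M^\circ_r|\le6\lambda.
\]
Put $Q=S-M^\circ$. Inside a block, \eqref{osc} gives
\[
|Q_r-Q_s|=\bigl|(S_r-\E_rS_{s+m})+(\E_sS_{s+m}-S_s)\bigr|\le6\lambda.
\]
It remains to bound $Q_t-Q_0$ at the multiples $t\le\rho$ of $m$. Write $S=W+e$ with $|e|\le k$. With $s$ running over multiples of $m$,
\[
Q_t-Q_0=\sum_{s<t}\E_s[W_{s+m}-W_s]+(e_t-e_0)-\sum_{s<t}(e_{s+m}-\E_se_{s+m}).
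\]
The middle term is at most $2k$ in absolute value. The last sum is a martingale with $m$ increments of variance at most $k^2$, so the expectation of its largest absolute value is at most $2k\sqrt m\le\lambda$. For the first sum, note that $W$ varies by at most $4\lambda+2k$ on a block. On $\{s\le\rho\}$, stopping at $\rho$ therefore gives
\[
\bigl|\E_s[W_{s+m}-W_s]\bigr|\le\E_s\bigl[A_{(s+m)\wedge\rho}-A_s+(4\lambda+2k)\I_{\rho<s+m}\bigr].
\]
The sum of the right-hand sides over $s\le\rho$ has expectation at most $2k+4\lambda+2k$. All contributions add up to at most $17\lambda+6k\le18\lambda$.
\end{proof}

The next lemma does not involve the oracle or the size of the game.

\begin{lemma}[selection of dates]\label{lem:select}
Step 4 increases the error by at most $25/k$. From any state, one transition of the new chain uses $O(R^2n^2)$ old transitions and other operations in the worst case, and $O(R^3n)$ in expectation.
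\end{lemma}
\begin{proof}
\emph{Part (a).} Let $W$ be a solution. A switch at level $\theta$ forces $W$ to cross $[\theta-1/k,\theta]$. Let $U$ be the number of upcrossings of this interval up to $\rho_W$. The betting strategy in Doob's upcrossing inequality gains at least $U/k-\varrho$. Its expected gain is at most $\E A_{\rho_W}\le H$. Hence $\E U\le k(\varrho+H)\le2R$.

There are at most $2U+1$ switches at this level, and at most $R$ levels. So the expected number of switches up to $\rho_W$ is at most $5R^2$. By Markov's inequality and Lemma \ref{lem:freeze}, part (a) increases the spread by at most $10/k$. After freezing, every path has at most $kHR^2+R\le2kHR^2$ switches.

\emph{Part (b).} Fix a solution $W$ of the game in (a). Let $\pi_r$ be the probability, given $Z_r$, that $r$ is selected. Define
\[
\bar W_n=W_n,\qquad \bar W_r=\pi_r[\E_r\bar W_{r+1}]_{l_r}^{u_r}+(1-\pi_r)\E_r\bar W_{r+1}.
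\]
By backward induction, the game on the selected dates with the same terminal values has the solution $[\E_r\bar W_{r+1}]_{l_r}^{u_r}$ at a selected date $r<n$. We show that $|\bar W-W|\le3/k$ at every state. The same bound then holds for that solution.

Fix a level $\theta$ for which some state is high, and let
\[
\phi_r=(\theta-1/k-\bar W_r)^+\le\varrho.
\]
We claim that $\phi_r\le1/k$ at every high state, and argue by backward induction. At date $n$ we have $\phi_n=0$ at high states. For $r<n$, the definition of $\bar W$ gives
\begin{equation}\label{lower}
\bar W_r\ge\min\{\E_r\bar W_{r+1},u_r\}.
\end{equation}
Hence $\phi_r\le\E_r\phi_{r+1}$ at every state that is not low. At a high state we have $\bar W_r\ge\pi_r\theta+(1-\pi_r)\E_r\bar W_{r+1}$, and so $\phi_r\le(1-\pi_r)\E_r\phi_{r+1}$.

Start from a high state at date $r<n$. Let $\kappa$ be the first later date that is high, low or equal to $n$, and let $q$ be the probability that $\kappa$ is not high. The two inequalities for $\phi$ and the induction hypothesis give
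\[
\phi_r\le(1-\pi_r)\E_r\phi_\kappa\le(1-\pi_r)(q\varrho+1/k)=(1-\pi_r)(1+Rq)/k.
\]
The lower probes at $r$ use a level $\theta'\ge\theta$. A path that becomes high for $\theta'$ before it becomes low for $\theta'$ also becomes high for $\theta$ before it becomes low for $\theta$. So each lower probe fails with probability at least $q$, and $1-\pi_r\le(1-q)^R$. Since $(1-q)^R(1+Rq)\le1$, the claim follows.

At a given state, choose $\theta=\lfloor kl_r\rfloor/k$. The claim yields $\bar W_r\ge l_r-3/k$. Together with \eqref{lower} and backward induction, this gives
\[
\bar W_r\ge\max\bigl\{l_r,\min\{\E_rW_{r+1},u_r\}\bigr\}-3/k=W_r-3/k.
\]
The upper probes give the opposite bound in the same way. Applying this to $V$ and $V^\pm$, we find that the defect grows by at most $3/k$ and the spread by at most $6/k$.

\emph{Part (c).} Given $Z_r$, the future of the main path has the same law as a probe. Regard it as a lower and an upper probe at every date. The expected number of selected dates in $(0,n)$ is then at most $R$ times the expected number of failures of the main path.

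A lower failure at date $r$ with level $\theta$ is followed by a switch at level $\theta$ before the next high date, unless $r$ is the last high date for $\theta$. The same holds for upper failures, and different failures give different switches. Probes of each kind use at most $2R$ levels. So a path has at most $2kHR^2+4R$ failures, and the expected number of selected dates after $0$ is at most $3kHR^3$.

Cutting the new chain amounts to freezing it after $n'$ transitions on the event that date $n$ has not been reached. This event has probability at most $3/(kH)$. By Lemma \ref{lem:freeze}, the spread grows by at most $6/k$. The total increase of the error is $(10+3+6+6)/k$.

\emph{Cost.} Updating the switch counters takes $O(R)$ operations per date. One new transition passes at most $n$ dates, each with $2R$ probes of length at most $n$, which gives the worst-case bound. For the expectation, regard the main path as a probe again. For a fixed kind and level, its probe intervals are disjoint, so all its probe intervals have total length at most $4Rn$. The actual probes therefore have expected total length at most $4R^2n$.
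\end{proof}

\subsection{Proof of Theorem \ref{thm:game}}\label{sec:mainproof}
We first show that $\mathrm{RDI}(x_0,\delta)$ is within $\delta$ of $Y(x_0)$ with probability at least $3/4$, for every state $x_0$. This is clear for $\delta\ge1/2$. We argue by induction on $\lceil\log_2(1/\delta)\rceil$, which is possible because $k_i\delta/2\ge2\delta$.

\emph{Number of calls.} The bounds on width, range and number of dates in Steps 1--4 are enforced by clipping and freezing. They hold whatever the oracle answers. Hence there is an absolute constant $c$ such that one transition of the output of a stage uses at most $k^c$ transitions of its input, oracle calls and other operations. Line 7 of Algorithm \ref{alg} uses at most an absolute number $K_0$ of transitions and operations. By \eqref{ki}, the numbers of input transitions, oracle calls and other operations in stage $i$ are each at most
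\[
N_i=2K_0k_i^{26c}.
\]
Let $\nu_i$ be the smallest odd integer that is at least $8\log(10\cdot2^iN_i)$. By the induction hypothesis and Hoeffding's inequality, an oracle call in stage $i$ misses its tolerance with probability at most $e^{-\nu_i/8}\le1/(10\cdot2^iN_i)$.

\emph{Accuracy.} Consider an ideal run, in which every oracle answer that misses its tolerance is replaced by the exact value. The ideal run and the real run coincide with probability at least $9/10$. In the ideal run the answers are still independent given their arguments, so the chains are Markov and the preceding lemmas apply, conditionally on the initial values $w_0$.

Line 3 produces a game with $k_I^{10}$ transitions, range $k_I$ and error at most $25/k_I$. By Lemmas \ref{lem:center}--\ref{lem:select}, stage $i$ adds at most $101/k_i$. The error therefore never exceeds
\[
\frac{25}{k_I}+\sum_{i\ge1}\frac{101}{k_i}\le\frac{227}{k_1}\le\frac12.
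\]
In particular, the assumption that the defect is at most $1$ holds in every stage.

The last game has size $k_0$. In a tree with $K$ children per node, each level adds at most $k_0^{100}/\sqrt K$ to the root mean square error, because clipping is $1$-Lipschitz. With $K=40k_0^{400}$, the mean square error at the root is at most $1/40$. The tree thus estimates $V_0^-$ within $1/2$ with probability at least $9/10$. By \eqref{err}, the real run is accurate with probability at least $8/10$.

\emph{Cost.} Let $\mathcal Q(\delta)$ be the supremum over $x_0$ of the expected cost. At most $N_I$ transitions of the game in line 3 are simulated. By Lemma \ref{lem:select}, each has expected cost $O(k_I^6T)$. All other operations, including the recursive calls that return at once, number at most a fixed power of $k_I$. Since $k_I\le k_1\delta^{-2}$, there are absolute constants $C_1,c_1$ with
\[
\mathcal Q(\delta)\le C_1T\delta^{-c_1}+\sum_{i\ge1:\ k_i\delta<1}N_i\nu_i\,\mathcal Q(k_i\delta/2).
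\]
The product $N_i\nu_i$ is bounded by a fixed power of $k_i$, and $k_i\ge2^ik_0$. We can therefore choose an absolute $p\ge c_1$ with
\[
\sum_{i\ge1}N_i\nu_i(k_i/2)^{-p}\le\frac12.
\]
Induction gives $\mathcal Q(\delta)\le2C_1T\delta^{-p}$ for $\delta<1/2$. The median of $O(\log(1/\beta))$ runs with $\delta=\eps$ is the required estimate.

\emph{Stopping rules.} At each date $t<T$ the maximizer computes an estimate $\widehat Y_t$ of $Y_t$. Let $\tau$ be the first date with $l(X_t)\ge\widehat Y_t-\eps/3$, or $T$ if there is none. Replace inaccurate estimates by exact values, as above. This changes the expected payoff by at most $\eps/3$.

For $t<\tau$ we then have $l(X_t)<Y_t$, and hence $Y_t\le\E_tY_{t+1}$. So $Y$ is a submartingale up to $\tau$. For every $\sigma$, the payoff \eqref{payoff} is at least $Y_{\tau\wedge\sigma}-2\eps/3$, whose expectation is at least $Y_0-2\eps/3$. The minimizer stops at the first date with $u(X_t)\le\widehat Y_t+\eps/3$, and the argument is symmetric. \qed

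\subsection{Proof of Theorems \ref{thm:S} and \ref{thm:gen}}
In both cases we estimate $\E_0Y_1$, clip the result to $[0,1]$, and apply the link $f(x_0,\cdot)$. We write $f_t=f(X_t,\cdot)$. Both proofs reduce \eqref{rec} to games with a running reward.

\begin{lemma}[running reward]\label{lem:run}
Let $\psi_t\in[-1,1]$ and $-1\le a_t\le b_t\le2$ be readable functions of a Markov chain, and let $\widetilde Y_T\in[0,1]$ be a readable function of its final state. Define
\begin{equation}\label{run}
\widetilde Y_t=\bigl[\psi_t+\E_t\widetilde Y_{t+1}\bigr]_{a_t}^{b_t},\qquad1\le t<T.
\end{equation}
Then an $(\eps,\beta)$-estimate of $\E_0\widetilde Y_1$ takes $O(T(T/\eps)^p\log(1/\beta))$ transitions and operations in expectation.
\end{lemma}
\begin{proof}
Append $B_t=\sum_{1\le j<t}\psi_j$ to the state. Then $\widetilde Y_t+B_t$ is the value of a stopping game with obstacles $a_t+B_t$ and $b_t+B_t$, which lie in $[-T,T+1]$. At date $0$ use the obstacles $-T$ and $T+1$, so that the value there is $\E_0\widetilde Y_1$. Rescale to $[0,1]$ and apply Theorem \ref{thm:game}.
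\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
Divide $[0,1]$ into $J=\lceil2T/\eps\rceil$ equal cells, and let $f_t^J$ be the piecewise linear interpolant of $f_t$. Since $|f_t^J-f_t|\le1/J$ and the links are $1$-Lipschitz, replacing $f_t$ by $f_t^J$ changes the solution by at most $\eps/2$.

The link $f_t^J$ is an average of clipping maps, and we draw one of them at random. Let $U_t$ be uniform on $[0,1]$ and independent of everything else. Consider the cells on which the slope of $f_t^J$ exceeds $U_t$. Any two of them contain points with $f_t'>U_t$. Since $f_t$ is S-shaped, $f_t'>U_t$ on every cell between them. Their union is therefore an interval $[\alpha_t,\omega_t]$; we set $\alpha_t=\omega_t=0$ if there are none.

A cell belongs to this interval with probability equal to its slope. Averaging over $U_t$ thus gives
\[
f_t^J(y)=f_t(0)+\E_{U_t}\bigl([y]_{\alpha_t}^{\omega_t}-\alpha_t\bigr),\qquad y\in[0,1].
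\]
On the chain $(X_t,U_t)$, consider \eqref{run} with $\widetilde Y_T=g(X_T)$ and
\[
\psi_t=f_t(0)-\alpha_t,\qquad a_t=f_t(0),\qquad b_t=f_t(0)+\omega_t-\alpha_t.
\]
By backward induction, the average of $\widetilde Y_t$ over $U_t$ is exactly the solution for the links $f_t^J$. A transition of this chain costs $O(J)$. Lemma \ref{lem:run} with accuracy $\eps/2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $c_t=\E_tY_{t+1}$ and $0<h\le1$. Suppose that at every state we can draw, with fresh randomness, a number $w_t\in[0,1]$ such that $|w_t-c_t|\le h$. On the chain $(X_t,w_t)$ define
\[
\widetilde Y_T=g(X_T),\qquad
\widetilde Y_t=f_t(w_t)+\bigl[\E_t\widetilde Y_{t+1}-w_t\bigr]_{-h/2}^{h/2}.
\]
This is of the form \eqref{run}. We claim that $|\widetilde Y_t-Y_t|\le h/2$. Assume this at date $t+1$. Since $c_t-w_t\le h$,
\[
\widetilde Y_t-f_t(w_t)\ge[c_t-w_t-h/2]_{-h/2}^{h/2}=(c_t-w_t)^+-h/2\ge f_t(c_t)-f_t(w_t)-h/2.
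\]
The last step uses that $f_t$ is nondecreasing and $1$-Lipschitz. So $\widetilde Y_t\ge Y_t-h/2$, and the opposite bound is symmetric.

Applying Lemma \ref{lem:run} with accuracy $h/4$ therefore turns an estimator of $c_t$ with accuracy $h$ into one with accuracy $3h/4$. Start from $h=1$ and $w_t=1/2$, and repeat until $h\le\eps$. This takes $O(\log(1/\eps))$ levels.

At each level we ask Lemma \ref{lem:run} for failure probability $1/10$. It then uses at most $N=O(T(T/\eps)^p)$ transitions in expectation, whatever the values $w_t\in[0,1]$ are. Take each $w_t$ to be the median of $O(\log N)$ runs of the previous level, clipped to $[0,1]$, so that it is inaccurate with probability at most $1/(10N)$. Comparison with an ideal run, as in Section \ref{sec:mainproof}, shows that every level succeeds with probability at least $8/10$. Each level multiplies the expected cost by $O(N\log N)$. A final median gives the failure probability $\beta$.
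\end{proof}

\section{Examples}\label{sec:examples}
The constants in RDI are too large for numerical experiments. We show instead what the theorems give for two continuous-time problems in $\R^d$.

\paragraph{Example 1: game options.}
Let $d\xi_t=b(\xi_t)\,dt+\Sigma(\xi_t)\,dB_t$ on $[0,1]$, where $B$ is a $d$-dimensional Brownian motion. Assume that $b$, $\Sigma$ and the functions $0\le l\le u\le1$ are $K$-Lipschitz for the Euclidean and Frobenius norms. The players choose stopping times in $[0,1]$, and the payoff is \eqref{payoff} with $\xi$ in place of $X$. Put $\Gamma=1+|\xi_0|+|b(0)|+\|\Sigma(0)\|$.

Let $X_j$ be the Euler scheme with step $1/T$. The Burkholder--Davis--Gundy and Gronwall inequalities have constants independent of $d$, and they give
\[
\E\max_j|\xi_{j/T}-X_j|^2\le C_K\Gamma^2T^{-1},\qquad
\E\sup_{(j-1)/T\le t\le j/T}|\xi_t-\xi_{j/T}|^4\le C_K\Gamma^4T^{-2}.
\]
Hence $\eta=\sup_t|\xi_t-X_{\lceil tT\rceil}|$ satisfies $\E\eta\le C_K'\Gamma T^{-1/4}$.

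Let $Y_0$ be the value of the discrete game, with $g=l$. Suppose that one player follows an optimal rule of this game, and round the opponent's stopping time up to the grid. The payoff changes by at most $K\eta$, except when the rounding turns $\sigma<\tau$ into a tie. This exception occurs only when the maximizer follows the discrete rule, and then $l\le u$ shows that the true payoff is still at least the discrete one minus $K\eta$. So the upper and lower values of the continuous game are both within $K\E\eta$ of $Y_0$.

By Theorem \ref{thm:game}, the price of the option can be computed to accuracy $\eps$ with $O_K(\Gamma^4\eps^{-p-4})$ Euler steps, payoff evaluations and other operations. This is polynomial in $d$ and $1/\eps$ whenever $\Gamma$ and the cost of evaluating the coefficients and payoffs are polynomial in $d$. No ellipticity is needed.

\paragraph{Example 2: stiff reaction--diffusion equations.}
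For $\Lambda\ge1$ consider
\[
\partial_tv+\tfrac12\Delta v+\Lambda F(x,v)=0\quad\text{on }[0,1)\times\R^d,\qquad v(1,\cdot)=g.
\]
Assume that $g$ takes values in $[0,1]$, that $F$ is $1$-Lipschitz in each argument and nonincreasing in $v$, and that $F(x,0)\ge0\ge F(x,1)$. Then $|F|\le1$ for $v\in[0,1]$, and the mild solution takes values in $[0,1]$. For $T\ge\Lambda$, the links $f(x,y)=y+(\Lambda/T)F(x,y)$ are admissible in \eqref{rec}. We take $X_j=B_{j/T}$, where $B$ is a Brownian motion started at $x_0$.

Let $U_t=v(t,B_t)$. The process $M_t=U_t-U_0+\Lambda\int_0^tF(B_s,U_s)\,ds$ is a martingale bounded by $2\Lambda$. Put $t_j=j/T$ and $c_j=\E_{t_j}U_{t_{j+1}}$. For $t_j\le s\le t_{j+1}$ we have $|U_s-c_j|\le|M_s-M_{t_j}|+2\Lambda/T$. Therefore
\[
\E\bigl|U_{t_j}-f(X_j,c_j)\bigr|\le\frac\Lambda T\Bigl(\sqrt{d/T}+\|M_{t_{j+1}}-M_{t_j}\|_{L^2}+\frac{2\Lambda}T\Bigr).
\]
The links are $1$-Lipschitz, so these errors add up without amplification. By the Cauchy--Schwarz inequality,
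\[
|v(0,x_0)-Y_0|\le(\Lambda\sqrt d+4\Lambda^2)/\sqrt T.
\]

Suppose that $F(x,\cdot)$ is convex and then concave, as for $F=-(v-a(x))^3/3$ with a $1$-Lipschitz function $a:\R^d\to[0,1]$. Then Theorem \ref{thm:S} computes $v(0,x_0)$ at a cost polynomial in $d$, $\Lambda$ and $1/\eps$. For general $F$, Theorem \ref{thm:gen} gives the cost $(d\Lambda/\eps)^{O(\log(1/\eps))}$, which is polynomial in $d$ and $\Lambda$ at each fixed accuracy. The multilevel Picard bounds of \cite{HJKNW}, which do not assume that $F$ is monotone, grow at least exponentially in $\Lambda$.

\section{Conclusion and discussions}\label{sec:discussion}
We have shown that stopping games on arbitrary state spaces can be solved by simulation at a cost linear in the number of dates and polynomial in the inverse accuracy. The method keeps a random set of dates in each iteration and uses coarser estimates to decide which ones. Polynomial cost extends to all S-shaped links.

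The results have two limitations. First, the exponent $p$ is enormous, mainly because the last game is solved by a full simulation tree. The theorems settle a question of complexity and do not give a practical scheme. The best exponent is unknown.

Second, for general nondecreasing nonexpansive links we have proved only a quasi-polynomial bound. The game in the proof of Theorem \ref{thm:gen} needs the previous estimate at every date, and we do not know how to restrict it to a few random dates. Whether these links, or vector-valued recursions such as those of games with several controlled states, admit polynomial cost remains open.

\begin{thebibliography}{99}
\bibitem{AAIKS} A.~AmaniHamedani, A.~Aouad, S.~I\c{s}{\i}k, T.~Kesselheim and A.~Saberi. Bayesian optimal stopping: invincible prophets and achievable philosophers. arXiv:2611.26829, 2026.
\bibitem{AB} L.~Andersen and M.~Broadie. Primal-dual simulation algorithm for pricing multidimensional American options. \emph{Management Science}, 50:1222--1234, 2004.
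\bibitem{BJKK} C.~Beck, A.~Jentzen, K.~Kleinberg and T.~Kruse. Nonlinear Monte Carlo methods with polynomial runtime for Bellman equations of discrete time high-dimensional stochastic optimal control problems. arXiv:2303.03390, 2023.
\bibitem{BJK} C.~Beck, A.~Jentzen and T.~Kruse. Nonlinear Monte Carlo methods with polynomial runtime for high-dimensional iterated nested expectations. arXiv:2009.13989, 2020.
\bibitem{BevJ} C.~Beveridge and M.~Joshi. Monte Carlo bounds for game options including convertible bonds. \emph{Management Science}, 57:960--974, 2011.
\bibitem{BG} M.~Broadie and P.~Glasserman. Pricing American-style securities using simulation. \emph{Journal of Economic Dynamics and Control}, 21:1323--1352, 1997.
\bibitem{CCG} S.~Cetin, Y.~Chen and D.~A.~Goldberg. Online stochastic packing and combinatorial allocation with general correlations. arXiv:2508.13458, 2025.
\bibitem{CG} Y.~Chen and D.~A.~Goldberg. Polynomial time algorithm for optimal stopping with fixed accuracy. arXiv:1807.02227.
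\bibitem{Dynkin} E.~B.~Dynkin. Game variant of a problem on optimal stopping. \emph{Soviet Mathematics Doklady}, 10:270--274, 1969.
\bibitem{FLT} J.~Fu, L.~Li and M.~Tang. Random source iteration method: mitigating the ray effect in the discrete ordinates method. arXiv:2502.15454, 2025.
\bibitem{Giles} M.~B.~Giles. Multilevel Monte Carlo path simulation. \emph{Operations Research}, 56:607--617, 2008.
\bibitem{HK} M.~B.~Haugh and L.~Kogan. Pricing American options: a duality approach. \emph{Operations Research}, 52:258--270, 2004.
\bibitem{Heinrich} S.~Heinrich. Monte Carlo complexity of global solution of integral equations. \emph{Journal of Complexity}, 14:151--175, 1998.
\bibitem{HJKNW} M.~Hutzenthaler, A.~Jentzen, T.~Kruse, T.~A.~Nguyen and P.~von Wurstemberger. Overcoming the curse of dimensionality in the numerical approximation of semilinear parabolic partial differential equations. \emph{Proceedings of the Royal Society A}, 476:20190630, 2020.
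\bibitem{Kifer} Y.~Kifer. Game options. \emph{Finance and Stochastics}, 4:443--463, 2000.
\bibitem{LS} F.~A.~Longstaff and E.~S.~Schwartz. Valuing American options by simulation: a simple least-squares approach. \emph{Review of Financial Studies}, 14:113--147, 2001.
\bibitem{Neveu} J.~Neveu. \emph{Discrete-Parameter Martingales}. North-Holland, 1975.
\bibitem{Rogers} L.~C.~G.~Rogers. Monte Carlo valuation of American options. \emph{Mathematical Finance}, 12:271--286, 2002.
\bibitem{SW} Y.~Syed and G.~Wang. Optimal randomized multilevel Monte Carlo for repeatedly nested expectations. In \emph{International Conference on Machine Learning}, 2023.
\bibitem{MUSE} Z.~Zhou, G.~Wang, J.~Blanchet and P.~W.~Glynn. Unbiased optimal stopping via the MUSE. arXiv:2106.02263, 2021.
\end{thebibliography}
\end{document}
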